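\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=2cm,left=2.5cm,right=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand\Capa{\operatorname{Cap}}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbf E}
\newcommand\PP{\mathbf P}
\newcommand\cN{\mathcal N}
\newcommand\err{\mathfrak e}
\newcommand\eps{\epsilon}
\newcommand\br[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}
\title{The scaling limit and the capacity of the range of long-range self-avoiding walks on $\Z$, $\Z^2$ and $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that strictly self-avoiding walks on $\Z^d$, $d\le3$, with spread-out long-range steps have a scaling limit slightly below their upper critical dimension. The critical exponents $\gamma$ and $\nu$ exist and differ from their mean-field values. We also show that the mean capacity of the range obeys hyperscaling.
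\end{abstract}

\section{Introduction}
Let $d\in\{1,2,3\}$, $\alpha=(d+\eps)/2$ with $\eps>0$, and $R\ge1$. A self-avoiding walk $X=(X_0,\ldots,X_{n-1})$ is a sequence of $n\ge1$ distinct vertices of $\Z^d$ with $X_0=0$. We give it the weight
\[z^n\prod_{i=1}^{n-1}D(X_i-X_{i-1}),\qquad D(x)\overset{\text{def}}{=}\max(|x|,R)^{-d-\alpha}.\]
The total weight $\chi(z)$ is finite exactly when $z$ is below a critical value $z_c$, and normalizing then gives a law $\mathbb P_z$. We study the limit $z\uparrow z_c$ of the walk and of the capacity of its range, where for a finite set $S$,
\begin{equation}\label{eq:cap}
\Capa_z(S)\overset{\text{def}}{=}\frac1{\mathbb E_z[n]}\sum_{x\in\Z^d}\mathbb P_z[(x+X)\cap S\neq\emptyset].
\end{equation}
If $X$ is replaced by a simple random walk whose length tends to infinity, \eqref{eq:cap} becomes the usual capacity.

For simple random walks, Chang \cite{Chang} proved that the capacity of the range concentrates on $\Z^4$, whereas on $\Z^3$ it has a random scaling limit of order $\sqrt n$. Below dimension four, two paths started at a distance comparable to their size meet with a probability that does not vanish. This fact is also the main obstacle in the problem that motivates much of the theory of intersections \cite{Lawler}, namely the scaling limit of the self-avoiding walk: the constraint is felt at every scale. For the steps $D$ the borderline dimension is $2\alpha$, so $\eps>0$ puts us in this regime. We construct the scaling limit when $\eps$ is small.

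\begin{theorem}\label{thm:limit}
There are $\eps_0>0$ and $R_0<\infty$ with the following property. For $0<\eps\le\eps_0$ there exist exponents
\[\gamma=1+\frac{\eps}{4\alpha}+o(\eps),\qquad \nu=\frac\gamma\alpha,\]
and a rotation invariant random c\`adl\`ag path $\mathsf X:[0,1]\to\R^d$, all depending only on $d$ and $\eps$, such that for every $R\ge R_0$ there are $A,B>0$ for which, as $z\uparrow z_c$,
\begin{equation}\label{eq:gamma}
\chi(z)\sim A(z_c-z)^{-\gamma},
\end{equation}
and, under $\mathbb P_z$,
\begin{equation}\label{eq:limit}
\big(n\log(z_c/z),\ Bn^{-\nu}X_{\lfloor n\,\cdot\rfloor}\big)\longrightarrow(\tau,\mathsf X)\quad\text{in distribution}.
\end{equation}
Here $X_n=X_{n-1}$, paths carry the Skorokhod $J_1$ topology, and $\tau$ is a Gamma variable of shape $\gamma$ independent of $\mathsf X$.
\end{theorem}

Without self-avoidance one has $\gamma=1$, $\nu=1/\alpha$ and an $\alpha$-stable limit. The path $\mathsf X$ is not $\alpha$-stable, see Remark~\ref{rem:stable}. Our second result says that two independent self-avoiding walks still see each other in the limit. It is the counterpart of $\mathbb E[\Capa(X[0,n])]\sim c\sqrt n$ for simple random walks on $\Z^3$.

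\begin{theorem}\label{thm:cap}
In the setting of Theorem~\ref{thm:limit}, the limit
\[g_*=\lim_{z\uparrow z_c}\chi(z)^{-d/\alpha}\,\mathbb E_z[n]\,\mathbb E_z[\Capa_z(X)]\]
exists, does not depend on $R$, and satisfies $c\eps\le g_*\le C\eps$. In particular $\mathbb E_z[\Capa_z(X)]$ is asymptotic to a positive multiple of $\mathbb E_z[n]^{d\nu-1}$.
\end{theorem}

As on $\Z^3$ in \cite{Chang}, there is no weak law of large numbers (Remark~\ref{rem:LLN}). Note that the length $n$ is random under $\mathbb P_z$. We treat neither walks of a prescribed length nor nearest-neighbour steps.

Above the upper critical dimension, the scaling limit of the self-avoiding walk is Brownian motion by Hara and Slade \cite{HS}, or a stable process for long-range steps by Heydenreich \cite{Hey}. On $\Z^4$, Bauerschmidt, Brydges and Slade \cite{BBS} found the logarithmic correction to the susceptibility of the weakly self-avoiding walk. Below the upper critical dimension, the expansion of $\gamma$ and the relation $\gamma=\alpha\nu$ are the zero-component case of predictions of Fisher, Ma and Nickel \cite{FMN}. Non-Gaussian renormalization group flows were constructed by Brydges, Mitter and Scoppola \cite{BMS} and, for a supersymmetric field on $\Z^3$, by Mitter and Scoppola \cite{MS}. The closest work is that of Slade \cite{Slade}. For the long-range \emph{weakly} self-avoiding walk, he bounded the susceptibility above and below by powers with exponents $1+\frac{\eps}{4\alpha}\pm C\eps^2$; see \cite{LSW} for the critical two-point function. His error term is smaller than ours, but those bounds give neither the existence of $\gamma$ nor a limit for the path. To our knowledge, Theorem~\ref{thm:limit} is the first scaling limit of a self-avoiding walk on $\Z^d$ that is neither mean-field nor ballistic. For loop-erased walks on $\Z^3$, the scaling limit is due to Kozma \cite{Kozma} and that of the capacity to Markering \cite{Mar}.

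The proof goes as follows. We cut the walk at its steps of size larger than $e^{t/\alpha}$. The pieces are independent except that they avoid each other, and the strength of this interaction is their rescaled mean capacity $\lambda_t$. A differential equation in $t$ shows that $\lambda_t$ settles at order $\eps$. The idea of differentiating in a cutoff on the step size is borrowed from Hutchcroft's work on long-range percolation \cite{Hut}; it is a real-space form of Polchinski's equation. We then prove that large-scale observables hardly respond to any change at small scales, once one parameter is tuned. Splitting a perturbation into a mass, a coupling constant and a contracting remainder is the usual scheme \cite{BMS,Slade}. The new point is to let the walk have up to three holes and avoid an \emph{arbitrary} obstacle. This class is closed under a change of scale, so no cluster expansion is needed. Finally, in the spirit of \cite{Kozma}, we interpolate between the lattice model, a model in $\R^d$ and its dilates.

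\paragraph{Organization of the paper}
Section~\ref{sec:notation} sets up the notation. Section~\ref{sec:flow} controls $\lambda_t$, and Section~\ref{sec:response} compares two models. Theorems~\ref{thm:limit} and~\ref{thm:cap} are proved in Sections~\ref{sec:limit} and~\ref{sec:cap}.

\section{Notation}\label{sec:notation}
We always assume $\eps\le1/10$, so that $1/\alpha\ge5/8$ and $d/\alpha=2-\eps/\alpha\ge3/2$.
\begin{itemize}
\item Jump kernels: $p$ is a fixed, strictly positive, radial Schwartz probability density whose spectrum (the support of its Fourier transform) lies in the unit ball. Put $r_t=e^{t/\alpha}$ and $p_t=r_t^{-d}p(\cdot/r_t)$. If $t\ge0$ and $f$ has polynomial growth and spectrum in the ball of radius $2$, then by Poisson summation,
\begin{equation}\label{eq:poisson}
\sum_{x\in y+\Z^d}p_t(x)f(x)=\int p_tf\qquad\text{for all }y\in\R^d.
\end{equation}
\item Sites: points of $\R^d$ carrying a label from a finite set. A \emph{conflict} relation is a symmetric relation that only holds between sites at distance at most $1$.
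\item Chains: finite non-empty sequences $\omega$ of sites, with first and last positions $\omega^-$ and $\omega^+$. The \emph{shape} of $\omega$ is its class modulo translations by $\Z^d$. We put $v(\omega,\omega')=1$ if some site of $\omega$ conflicts with some site of $\omega'$, and $v(\omega,\omega')=0$ otherwise.
\item Integral per unit cell: for a $\Z^d$-invariant measure and integrand, $\int^\circ$ is the integral over configurations in which a chosen endpoint lies in $[0,1)^d$. It does not depend on the choice.
\item System started at $t_0\ge0$: a conflict relation and a measure $W_{t_0}$ on chains, both invariant under $\Z^d$ and under $x\mapsto-x$. The measure is also invariant under reversal of chains. These initial chains have length $|\sigma|=1$ unless stated otherwise, and lengths add under concatenation. The system with \emph{fugacity} $z$ is obtained by multiplying $W_{t_0}(d\sigma)$ by $z^{|\sigma|}$.
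\item Clusters: for $t\in[t_0,\infty]$, $W_t$ is the measure on concatenations $\omega=\sigma_1\cdots\sigma_k$, $k\ge1$, with \emph{marks} $u_i\in(t_0,t]$ on the jumps between the $\sigma_i$, given by
\[W_t(d\omega)=\prod_{i\le k}W_{t_0}(d\sigma_i)\prod_{i<k}e^{-u_i}p_{u_i}(\sigma_{i+1}^--\sigma_i^+)\,du_i\prod_{i<j}(1-v(\sigma_i,\sigma_j)).\]
Cutting a chain at the marks larger than $t$ gives its \emph{$t$-clusters}, and $N_t$ is their number. The formula remains true with $t_0$ replaced by a later time, so a system can be restarted.
\item Normalizations: $\chi_t=\int^\circ dW_t$, $a_t=e^{-t}\chi_t$ and $\mu_t=W_t/(\chi_tr_t^d)$. The law $\PP_t$ of the shape of a $t$-cluster is given by $\E_t[G]=\chi_t^{-1}\int^\circ G\,dW_t$. Put $\ell_t=\E_t|\omega|$ and $\br\omega=\br\omega_t=2+\operatorname{diam}(\omega)/r_t$.
\item Obstacles: measurable functions $\varphi$ from sites to $[0,1]$, equal to $1$ outside a bounded set. The \emph{support} is $\{\varphi\ne1\}$, and $\varphi(\omega)$ is the product of $\varphi$ over the sites of $\omega$. The obstacle $\varphi_\omega$ is the indicator of having no conflict with $\omega$.
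\item Rescaled capacity: $b_t(\varphi)=\int(1-\varphi(\omega'))\mu_t(d\omega')$, $b_t(\omega)=b_t(\varphi_\omega)$ and $\lambda_t=\E_t[b_t(\omega)]$.
\item Regularity: with $Q=10^4$, a system is \emph{$K$-regular} at time $t$ if $\lambda_t>0$ and $\br\omega_t$, $b_t(\omega)/\lambda_t$ and $|\omega|/\ell_t$ all have norm at most $K$ in $L^Q(\PP_t)$.
\item Constants: $L=e^s$, where $s$ is the size of a time step. Constants $c,C$ may depend on $K$ but not on $s$, while $C_L$ and $O_L$ may depend on $s$. We take $\eps$ small after choosing $s$, so that $L^{d/\alpha}\asymp L^2$.
\end{itemize}

\section{Flow of the clusters: the rescaled capacity stays of order $\eps$}\label{sec:flow}
The goal of this section is Proposition~\ref{prop:flow}, which rests on three lemmas.

To \emph{attach} a $t$-cluster $\sigma$ to a point $y$ with mark $u\ge t$ means to sample it from $\chi_t^{-1}p_u(\sigma^--y)W_t(d\sigma)$, or from the same measure with $\sigma^+$ in place of $\sigma^-$. This measure is bounded by $C\mu_t$. By \eqref{eq:poisson} it is a probability measure, under which the shape has law $\PP_t$ whatever $y$ and $u$. If clusters are attached successively, then given the shapes and marks, the jumps are independent and centred, with $k$-th moments at most $C_kr_u^k$. In the expectation of a function as in \eqref{eq:poisson}, they may be replaced by independent vectors with densities $p_u$.

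\begin{lemma}\label{lem:forest}
Let the system be $K$-regular at time $t$. Produce $t$-clusters one after another and draw a forest with $k\le3$ edges on some of them. Suppose that, given the earlier clusters, the first cluster of each tree has shape law $\PP_t$, the other clusters of the forest are integrated against measures bounded by $C\mu_t$, and the remaining ones against probability measures. Then the product of $v$ over the edges has integral at most $C\lambda_t^k$.
\end{lemma}
\begin{proof}
Integrating in reverse order, we get $C$ times a product over the trees. In each tree one vertex is integrated against $\PP_t$ and the others against $\mu_t$, and by translation invariance it does not matter which. A star with $j$ edges gives $\E_t[b_t^j]\le(K\lambda_t)^j$. A path with three edges gives $\E_t\int b_t(\sigma)v(\sigma,\sigma')b_t(\sigma')\mu_t(d\sigma')\le\E_t[b_t^3]$, since $2xy\le x^2+y^2$.
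\end{proof}

Fix $t$ and $s$. Put $q=a_t(1-1/L)$ and, when $q<1$, $\Lambda=1/(1-q)$. A \emph{leg} consists of $k\ge0$ successively attached $t$-clusters, where $k$ has law $(1-q)q^k$ and the marks $u$ are independent with $e^{t-u}$ uniform on $[1/L,1]$. A \emph{free chain} is a $t$-cluster followed by a leg.

\begin{lemma}\label{lem:step}
Let the system be $K$-regular at time $t$, with $a_t,a_{t+s}\in[\frac12,2]$. Let $\lambda_t$ and $\eps$ be small in terms of $K$ and of an upper bound for $s$. Then $q<1$, $\Lambda\asymp L$, and $\PP_{t+s}$ is the law of a free chain conditioned on an event of probability $1-O_L(\lambda_t)$. Moreover,
\begin{equation}\label{eq:step}
\lambda_{t+s}=(1+O_L(\lambda_t))\Lambda^2L^{-d/\alpha}\lambda_t,\quad \ell_{t+s}=(1+O_L(\lambda_t^{1/2}))\Lambda\ell_t,\quad b_{t+s}(\varphi)\le CL^{-1}b_t(\varphi),
\end{equation}
and the system is $C(1+KL^{-1/8})$-regular at time $t+s$. In this lemma, $C$ does not depend on $K$.
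\end{lemma}
\begin{proof}
We have $\chi_{t+s}/\chi_t=\sum_{k\ge1}q^{k-1}\pi_k$, where $\pi_k\ge1-Ck^2\lambda_t$ is the probability that $k$ successively attached clusters have no conflict. The left side lies in $[L/4,4L]$. The terms $k\le100L$ force $q\le1-1/(8L)$, and then the sum is $\Lambda(1-O_L(\lambda_t))$. This gives the first assertions.

Up to a factor $1+O_L(\lambda_t)$, the measure $\mu_{t+s}$ is thus obtained by starting a free chain from $L^{-d/\alpha}\mu_t$ and forbidding conflicts. A union bound over the clusters gives the bound on $b_{t+s}(\varphi)$ and the upper bound on $\lambda_{t+s}$. By Bonferroni's inequality, the error in the latter is at most a sum of terms with two conflicts, which is $O_L(\lambda_t^2)$ by Lemma~\ref{lem:forest}. The Cauchy--Schwarz inequality gives $\ell_{t+s}$.

Let $\rho r_{t+s}$ be the diameter of $k$ successively attached clusters together with their starting point. The displacements $\sigma^+-\sigma^-$ are independent and symmetric. A jump divided by $r_{t+s}$ has $j$-th moment at most $C_j/L$ for every $j\ge2$, because $\alpha<2$. The inequalities of Doob and Rosenthal give
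\begin{equation}\label{eq:diam}
\|\rho\|_Q\le C\big(KL^{-1/\alpha}\sqrt k+1+k/L\big)\le C(1+KL^{-1/8})(1+k/L).
\end{equation}
Likewise the sums of $b_t(\sigma)/\lambda_t$ and of $|\sigma|/\ell_t$ over a free chain have $L^Q$ norms at most $C(L+K\sqrt L)$. Together with \eqref{eq:step}, this proves regularity.
\end{proof}

Let $\omega_1$ have law $\PP_t$, attach $\omega_2$ to $\omega_1^+$ with mark $t$, and write $v_{12}=v(\omega_1,\omega_2)$. Define
\begin{gather*}
J=\int v(\omega_1,\omega')v(\omega_2,\omega')\mu_t(d\omega')=b_t(\omega_1)+b_t(\omega_2)-b_t(\omega_1\omega_2),\\
I_0=\E[v_{12}],\quad I_1=\E[v_{12}b_t(\omega_1)],\quad I_2=\E[J],\quad I_3=\E[v_{12}J],\quad I_4=\E[v_{12}|\omega_1|]/\ell_t.
\end{gather*}
Under regularity, $I_0,I_4\le C\lambda$ and $I_1,I_2,I_3\le C\lambda^2$. Cutting a cluster at its largest mark shows that, for almost every $t$,
\[\frac d{dt}\int^\circ G\,dW_t=e^{-t}\chi_t^2\,\E[(1-v_{12})G(\omega_1\omega_2)].\]
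Hence the logarithmic derivatives of $\chi_t$, of $\chi_t\ell_t$ and of $\chi_t^2r_t^d\lambda_t=\int^\circ\!\!\int v\,dW_tdW_t$ are $a(1-I_0)$, $2a(1-I_4)$ and $2a(2\lambda-2I_1-I_2+I_3)/\lambda$. With $\kappa=\lambda/a^2$, this gives
\begin{gather}
\frac d{dt}\frac1a=\frac1a-1+I_0,\label{eq:a}\\
\frac d{dt}\log\kappa=\frac\eps\alpha-\frac{2a}\lambda\big(2(I_1-\lambda I_0)+I_2-I_3\big),\qquad \frac d{dt}\log\frac\ell\chi=-2a(I_4-I_0).\label{eq:kappa}
\end{gather}

\begin{lemma}\label{lem:loop}
Suppose that on $[t-s,t]$ the system is $K$-regular, $a\in[\frac12,2]$ and $\lambda$ is small. There is $h_3\in[c,C]$ such that, at time $t$,
\[I_1-\lambda I_0=(h_3+o(1))\lambda^2,\quad I_2=(2h_3+o(1))\lambda^2,\quad I_3=o(\lambda^2),\quad I_4-I_0=(h_3+o(1))\lambda.\]
The errors tend to zero uniformly when first $\lambda,\eps\to0$ and then $s\to\infty$.
\end{lemma}
\begin{proof}
The law of $\omega_2$ is $p(\Delta/r_t)\mu_t(d\omega_2)$, where $\Delta=\omega_2^--\omega_1^+$. Decompose $\omega_1,\omega_2,\omega'$ into $(t-s)$-clusters, called subclusters. In $I_0,I_1,I_2$, replace these three chains by free chains, and replace each $v$ by its sum over pairs of subclusters. Each error term contains one more conflict, and its conflicts form a forest. To apply Lemma~\ref{lem:forest}, we generate each chain after the first from a subcluster that conflicts with an earlier chain. The errors are $O_L(\lambda^2)$ for $I_0$ and $O_L(\lambda^3)$ for $I_1,I_2$.

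Select $k$ distinct subclusters of a free chain in a prescribed order. Summing over their positions gives a factor $q^{k-1}\Lambda^k$ and cuts the rest of the chain into independent legs and $k-1$ extra jumps. Each chain integrated against $\mu_t$ gives a factor $L^{-d/\alpha}$. So the terms of $I_1$ and $I_2$ in which one subcluster takes part in both conflicts contribute at most $C\Lambda^3L^{-2d/\alpha}\lambda^2\le C\lambda^2/L$. In $I_3$, the three conflicts either form a forest or form a triangle. The triangles are bounded by the terms of $I_2$ just considered. Hence $I_3=o(\lambda^2)$.

In the remaining terms, by \eqref{eq:step}, each order of the selected subclusters has total mass $(1+o(1))\lambda_t$ per conflict, before multiplication by $p(\Delta/r_t)$. Follow the chains and conflicts from $\omega_1^+$ to $\omega_2^-$. Then $\Delta$ is the sum of the displacements of the legs on this route, up to at most one extra jump and the diameters of the selected subclusters. These corrections change $p(\Delta/r_t)$ by $o(1)$ on average, because $p$ is bounded and Lipschitz, a single jump is $o(r_t)$ in probability, and $\E_{t-s}[b_{t-s}(\sigma)\br\sigma_{t-s}]\le K^2\lambda_{t-s}$.

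By \eqref{eq:poisson}, the displacements of the legs may be replaced by independent symmetric vectors $r_t\Xi_i$ with a common law. Put $h_k=\E[p(\Xi_1+\dots+\Xi_k)]$, which lies in $[c,C]$ for $k\le3$ by \eqref{eq:diam}. The route has two legs in $I_0$. In $I_1$ it has two or three, according to the order of the two selected subclusters of $\omega_1$. In $I_2$ it has three for both orders in $\omega'$. Therefore
\[I_0=(h_2+o(1))\lambda,\qquad I_1=(h_2+h_3+o(1))\lambda^2,\qquad I_2=(2h_3+o(1))\lambda^2.\]
Finally $I_4=(h_2+h_3+o(1))\lambda$ by the computation of $I_1$, with $|\sigma|$ in place of $b_{t-s}(\sigma)$ and H\"older's inequality for the terms with an additional conflict.
\end{proof}

Dropping the conflicts across one jump shows that the total weight of chains of length $n$ is submultiplicative up to a constant factor. So finiteness of $\chi_T$ is an open condition on the fugacity, and $\chi_T$ increases continuously from $0$ to $\infty$ with it. Let $z_T$ be the fugacity for which $a_T=\frac12$.

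\begin{proposition}\label{prop:flow}
Given $K_0$, there are $K,\lambda_*,c,C>0$ such that the following holds for small $\eps$. Suppose that at every fugacity with $a_{t_0}\le2$, the system is $K_0$-regular at time $t_0$ and $\lambda_{t_0}\le\lambda_*$. Then at fugacity $z_T$:
\begin{itemize}
\item[(i)] On $[t_0,T]$ the system is $K$-regular and $a\in[\frac12,2]$. Moreover $e^T/2\le\chi_\infty\le e^T$.
\item[(ii)] $c\eps\le\lambda\le C\eps$ on $[t_1,T]$, where $t_1-t_0$ depends only on $\eps$ and on a lower bound for $\lambda_{t_0}$. If $\eps/K_0\le\lambda_{t_0}\le K_0\eps$, we may take $t_1=t_0$.
\item[(iii)] $\log(\ell_T/\ell_t)=\big(1-\frac{\eps}{4\alpha}+o(\eps)\big)(T-t)+O(1)$, uniformly in $t_1\le t\le T$.
\end{itemize}
\end{proposition}
\begin{proof}
Suppose first that $a\in[\frac12,2]$ on an interval starting at $t_0$. Choose $s_0$ so large that Lemma~\ref{lem:step} reproduces a regularity constant larger than $K_0$ after each step $s_0$. Applying it also with $s\le s_0$, we get $K$-regularity as long as $\lambda$ is small. Then $|\frac d{dt}\log\kappa-\frac\eps\alpha|\le C\kappa$. After a bounded time, Lemma~\ref{lem:loop} improves this to
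\[\frac\eps\alpha-C\kappa\le\frac d{dt}\log\kappa=\frac\eps\alpha-(8h_3+o(1))a\lambda\le\frac\eps\alpha-c\kappa.\]
So $\kappa\le C\max(\lambda_{t_0},\eps)$, and by continuity smallness is never lost. The same inequalities give (ii). On $[t_1,T]$ we may use Lemma~\ref{lem:loop} with $s\to\infty$ slowly as $\eps\to0$. It gives $\frac d{dt}\log(\ell/\chi)=(\frac14+o(1))(\frac d{dt}\log\kappa-\frac\eps\alpha)$. The last factor has a constant sign, and integrating yields (iii).

We now check the bounds on $a$. By \eqref{eq:a}, once $a$ is below $1$ it decreases, so $a\ge\frac12$ on $[t_0,T]$. If $a$ exceeded $2$, we could lower the fugacity until $\max_{[t_0,T]}a=2$. The maximum is attained at some $t<T$, and $a\ge1$ up to and slightly beyond $t$. By the first paragraph $I_0$ is small there. So $a$ increases strictly after $t$ by \eqref{eq:a}, a contradiction. Finally, dropping the conflicts between $T$-clusters gives $\chi_T\le\chi_\infty\le\chi_T/(1-a_T)$.
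\end{proof}

\section{Universality: two systems have the same large jumps}\label{sec:response}
Fix $T'\le T$. A \emph{test function of level $T'$} is a function $F$ of the list of marks larger than $T'$ and of the endpoints $x_i$ of the $T'$-clusters which, for each list of marks, has the form
\[F=\beta\cos\Big(\sum\nolimits_i\xi_i\cdot x_i\Big),\qquad|\beta|\le1,\quad\sum\nolimits_i\xi_i=0,\quad|\xi_i|\le1/r_{T'}.\]
Here $\beta$ and $\xi_i$ are measurable functions of the marks. We put $Z(F)=e^{-T}\int^\circ F\,dW_\infty$.

\begin{proposition}\label{prop:compare}
Given $K_0$, let $\eps$ be small. Consider two systems started at $t_1\le T'$, both $K_0$-regular at $t_1$, with $\eps/K_0\le\lambda_{t_1}\le K_0\eps$ and $a_T=\frac12$. With $\delta=c\eps$, every test function $F$ of level $T'$ satisfies
\[|Z^{(1)}(F)-Z^{(2)}(F)|\le C\eps^{-2}e^{3(T-T')}e^{-\delta(T'-t_1)}.\]
\end{proposition}

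Until the proof of the proposition we consider a single system. It satisfies $a_T=\frac12$ and the conclusions (i) and (ii) of Proposition~\ref{prop:flow} on $[t_1,T]$. The function $F$ is a linear combination of two test functions with bounded coefficients, and $t\in[t_1,T']$.

A \emph{hole} is a pair $(x,y)$ of points of $\R^d$, treated as a cluster with endpoints $x,y$ and no sites. Given $k$ labelled holes $\mathbf x=(x_1,y_1,\ldots,x_k,y_k)$ and an obstacle $\varphi$, define
\[\Gamma_k(\mathbf x;\varphi)=e^{kt-T}r_t^{(k-1)d}\sum\int F\prod_i\varphi(\sigma_i)W_t(d\sigma_i)\prod_{i<j}(1-v(\sigma_i,\sigma_j))\prod_{\text{jumps}}e^{-u}p_u(\cdot)1_{u>t}\,du.\]
The sum is over all sequences formed by the $k$ holes, in any order, and any number of $t$-clusters $\sigma_i$. Consecutive terms of a sequence are joined by a jump. For chains $\omega,\omega'$, put
\[H_1(\omega)=\Gamma_1(\omega^-,\omega^+;\varphi_\omega),\qquad H_2(\omega,\omega')=\Gamma_2(\omega^-,\omega^+,\omega'^-,\omega'^+;\varphi_\omega\varphi_{\omega'}).\]
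Drop $\varphi$ and the conflicts between the $k+1$ portions separated by the holes. The two outer portions have weight at most $1+e^{-t}\chi_\infty$, and the inner ones at most $Ce^{-t}r_t^{-d}(1+e^{-t}\chi_\infty)$. Hence
\begin{equation}\label{eq:trivial}
|\Gamma_k|\le Ce^{3(T-t)}\qquad(k\le3).
\end{equation}
Each endpoint of a hole appears only in $F$ and in at most one kernel $p_u$. So in each of these variables, $\Gamma_k$ has spectrum in the ball of radius $2/r_t$. Also, $\Gamma_k(\mathbf x;1)$ is an even function of $\mathbf x$.

Let $w=w(\mathbf x,\varphi)$ be the least $w\ge1$ such that $\mathbf x$ and the support of $\varphi$ lie in the ball $B(0,wr_t)$. With $P=48$, define
\begin{gather*}
m=\Gamma_1(0;1),\qquad g=\Gamma_2(0;1),\qquad\cN=\max_{k\le3}\sup_{\mathbf x,\varphi}w^{-P}|\Gamma_k(\mathbf x;\varphi)|,\\
S_1=\sup_{\mathbf x}w^{-P}|\Gamma_1(\mathbf x;1)-m|,\qquad S_2=\sup_{\mathbf x}w^{-P}|\Gamma_2(\mathbf x;1)-g|.
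\end{gather*}
These are functions of $t$, all bounded in absolute value by $2\cN$. We also need two weighted capacities,
\[\tilde b(\varphi)=\int(1-\varphi(\omega))\br\omega^P\mu_t(d\omega),\qquad\hat b(\varphi)=\int(1-\varphi(\omega))\br\omega^P\tilde b(\varphi_\omega)\mu_t(d\omega).\]
Like $b=b_t$, they are subadditive under products of obstacles. If $G\ge0$ is a function of the shape, its $\mu_t$-integral over the clusters meeting a ball of radius $wr_t$ is at most $C\E_t[(w+\br\omega)^dG]$. So by H\"older's inequality, for $\varphi$ supported in any such ball,
\begin{equation}\label{eq:holder}
b(\varphi)\le Cw^d,\qquad\tilde b(\varphi)\le Cw\,b(\varphi)^{0.9},\qquad\hat b(\varphi)\le Cw\,b(\varphi)^{0.9}\eps^{0.9}.
\end{equation}

\begin{lemma}\label{lem:remove}
For all $\mathbf x$ and $\varphi$,
\begin{align}
|\Gamma_2(\mathbf x;\varphi)-g|&\le Cw^P\big(S_2+\tilde b(\varphi)\cN\big),\label{eq:E2}\\
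|\Gamma_1(\mathbf x;\varphi)-\Gamma_1(\mathbf x;1)+agb(\varphi)|&\le Cw^P\big(\tilde b(\varphi)S_2+(\tilde b(\varphi)^2+\hat b(\varphi))\cN\big).\label{eq:E1}
\end{align}
\end{lemma}
\begin{proof}
Consider the obstacles $\varphi^\theta=1-\theta(1-\varphi)$, $\theta\in[0,1]$. Differentiate $\prod_i\varphi^\theta(\sigma_i)$ in $\theta$ and regard the differentiated cluster as a new hole. This gives
\[\Gamma_k(\mathbf x;\varphi)-\Gamma_k(\mathbf x;1)=a\int_0^1d\theta\int\mu_t(d\omega)\,\partial_\theta\varphi^\theta(\omega)\,\Gamma_{k+1}(\mathbf x,\omega^-,\omega^+;\varphi^\theta\varphi_\omega).\]
Here $-\partial_\theta\varphi^\theta(\omega)$ is non-negative, with integral $1-\varphi(\omega)$. When it is non-zero, the arguments of $\Gamma_{k+1}$ lie in $B(0,w\br\omega r_t)$. The case $k=2$ gives \eqref{eq:E2}. Inserting \eqref{eq:E2} in the case $k=1$ gives \eqref{eq:E1}.
\end{proof}

The next lemma says that everything except $m$ and $g$ contracts towards small scales.

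\begin{lemma}\label{lem:contract}
Let $s$ be large and then $\eps$ small. Let $t+s\le T'$, and denote quantities at time $t+s$ by a prime. Then
\begin{align}
\cN&\le\tfrac14\cN'+C_L\big(|m'|+|g'|+S_1'+S_2'\big),\label{eq:N}\\
S_1&\le\tfrac14S_1'+C_L\big(\eps^{0.9}(|m'|+S_2')+\eps^{1.8}\cN'\big),\label{eq:S1}\\
S_2&\le\tfrac14S_2'+C_L\big(|m'|+S_1'+\eps^{0.9}\cN'\big).\label{eq:S2}
\end{align}
\end{lemma}
\begin{proof}
Cut a sequence contributing to $\Gamma_k$ at the marks larger than $t+s$. The pieces without a hole are $(t+s)$-clusters. Regard the other $j\le k$ pieces as new holes, with endpoints $\mathbf x'$. Each consists of a leg, then holes joined by bridges, then a leg. Here a \emph{bridge} is a sequence of $i\ge0$ clusters and $i+1$ jumps between two given points.

Let $\psi=\prod\varphi_\sigma$, the product being over the $t$-clusters of the legs and bridges. Let $\Theta\in[0,1]$ be $\prod\varphi(\sigma)$ times the indicator that these clusters have no conflict. Then $\Gamma_k(\mathbf x;\varphi)$ is the sum, over the finitely many ways of dividing the holes into ordered groups, of
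\begin{equation}\label{eq:recursion}
\Lambda^{2j}L^{-j-(j-1)d/\alpha}\int\Theta\,\Gamma_j'(\mathbf x';\varphi\psi).
\end{equation}
The integral is over $2j$ independent legs and $k-j$ bridges, the weight of each bridge being multiplied by $e^tr_t^d$. The prefactor is of order $L^{2-j}$.

To bound a bridge, attach its clusters from both ends up to the jump with the largest mark $u_*$, and bound the kernel of that jump by $Cr_{u_*}^{-d}$. The bridges with $i$ clusters are then dominated by this construction, weighted by $Cq^ie^{-3(u_*-t)/2}$. Since $e^{t-u_*}$ is a minimum of $i+1$ uniform variables on $[1/L,1]$, the weight has $L^2$ norm at most $Cq^i((i+1)^{-3/2}+L^{-3/2})$. This remains summable, uniformly in $s$, after multiplication by any power of $1+i/L$.

So by \eqref{eq:diam}, the measure in \eqref{eq:recursion} has mass at most $C$, and $w'(\mathbf x',\varphi\psi)\le wL^{-1/\alpha}+\rho$ with $\int\rho^{100P}\le C$. A bridge is also dominated by $C_L$ times a pair of legs. By subadditivity, \eqref{eq:step} and \eqref{eq:holder},
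\begin{equation}\label{eq:dress}
\|b'(\psi)\|_{20}\le C_L\eps,\qquad\|\tilde b'(\psi)\|_{20}\le C_L\eps^{0.9},\qquad\|\hat b'(\psi)\|_{20}\le C_L\eps^{1.8}.
\end{equation}

\emph{Proof of \eqref{eq:N}.} If $w\ge L^{1/24}$, then \eqref{eq:recursion} is at most $CL(1+wL^{-1/\alpha})^P\cN'\le CL^{-1}w^P\cN'$ in absolute value. If $w<L^{1/24}$, then \eqref{eq:step} and \eqref{eq:holder} give $b'(\varphi)\le CL^{-7/8}$, $\tilde b'(\varphi)\le CL^{-3/4}$ and $\hat b'(\varphi)\le C\eps^{0.9}$. In this case we bound the term $j=3$ directly by $CL^{-1}\cN'$. We use \eqref{eq:E2} for $j=2$ and \eqref{eq:E1} for $j=1$. Apart from $C_L(|m'|+|g'|+S_1'+S_2'+\eps^{0.9}\cN')$, they contribute $CL^{-3/4}\cN'$ and $CL\cdot L^{-3/2}\cN'$ respectively.

\emph{Proof of \eqref{eq:S1}.} Take $k=j=1$ and $\varphi=1$, and put $f=\Gamma_1'(\cdot\,;1)-m'$. By \eqref{eq:E1} and \eqref{eq:dress}, we may replace $\Gamma_1'(\mathbf x';\psi)$ by $m'+f(\mathbf x')-a'g'b'(\psi)$. Since $\Theta=1$ with probability $1-O_L(\eps)$, H\"older's inequality lets us remove $\Theta$. By Lemma~\ref{lem:forest}, $\E[b'(\psi)]=\E[\sum_\sigma b'(\sigma)]+O_L(\eps^2)$, and the last expectation does not depend on $\mathbf x$. Altogether,
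\[\Gamma_1(\mathbf x;1)=\text{const}+\Lambda^2L^{-1}\E[f(\mathbf x')]+w^PO_L\big(\eps^{0.9}(|m'|+S_1'+S_2')+\eps^{1.8}\cN'\big).\]
By \eqref{eq:poisson}, $\E[f(\mathbf x')]=\E[f(\mathbf x+r_{t+s}\Xi)]=:U(\mathbf x)$. Here $\Xi$ is symmetric, its law does not depend on $\mathbf x$, and $\E|\Xi|^P\le C$. Because of its spectrum, $f$ is reproduced by convolution with a Schwartz kernel at scale $r_{t+s}$. Therefore
\[|\nabla^if(\mathbf x)|\le Cr_{t+s}^{-i}(1+|\mathbf x|/r_{t+s})^PS_1',\qquad i\le2.\]
As $U$ is even, $|U(\mathbf x)-U(0)|\le CL^{-2/\alpha}w^PS_1'$; use Taylor's formula if $w\le L^{1/\alpha}$, and the case $i=0$ otherwise. The coefficient of $S_1'$ is thus at most $CL^{1-2/\alpha}+C_L\eps^{0.9}\le\frac14$.

\emph{Proof of \eqref{eq:S2}.} Take $k=2$ and $\varphi=1$. By \eqref{eq:E1} and \eqref{eq:dress}, the terms $j=1$ are $w^PO_L(|m'|+S_1'+\eps^{0.9}\cN')$. In the term $j=2$, removing $\Theta$ and $\psi$ costs $w^PO_L(\eps^{0.9}\cN')$, by the identity in the proof of Lemma~\ref{lem:remove}. We now argue as above with $f=\Gamma_2'(\cdot\,;1)-g'$ and one derivative. This gives the coefficient $CL^{-1/\alpha}$ for $S_2'$.
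\end{proof}

From now on $s$ is fixed, and $C$ may depend on it. We control $m$ and $g$ through two quantities whose derivatives are explicit:
\[M=Z(FN_t)=a\,\E_t[H_1(\omega)],\qquad Y=\frac{a^2}2\,\E_t\int v(\omega,\omega')H_2(\omega,\omega')\mu_t(d\omega').\]
Thus $Y$ is defined like $Z(F)$, except that exactly one pair of $t$-clusters is in conflict. Put
\[V=M-2Y,\qquad\err=S_1+\eps^{0.9}(|m|+S_2)+\eps^{1.8}\cN.\]

\begin{lemma}\label{lem:ode}
We have $2Y=a^2\lambda g+O(\err)$ and $V=am-2a^2\lambda g+O(\err)$. Moreover,
\[\frac{dV}{dt}=-aV+O(\err),\qquad\frac{dY}{dt}=\varpi Y-aI_0V+O(\eps^{0.9}\err),\]
where $|\varpi|\le C\eps$, and $\varpi\ge2\delta$ for $t\ge t_1+C$, with $\delta=c\eps$.
\end{lemma}
\begin{proof}
When $t$ crosses a mark, two consecutive clusters $\omega_1,\omega_2$ merge and $N_t$ drops by one. A sequence stops contributing to $Y$ if these were its conflicting pair. It starts contributing if its only conflicts were those of $\omega_1$ and of $\omega_2$ with the same third cluster. Hence
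\begin{align*}
dM/dt&=-a^2\E[(1-v_{12})H_1(\omega_1\omega_2)],\\
dY/dt&=-a^2\E[v_{12}H_1(\omega_1\omega_2)]+a^3\E\Big[(1-v_{12})\int v(\omega_1,\omega')v(\omega_2,\omega')H_2(\omega_1\omega_2,\omega')\mu_t(d\omega')\Big].
\end{align*}
Let $\omega$ be $\omega_1$ or $\omega_1\omega_2$. By Lemma~\ref{lem:remove} and \eqref{eq:holder}, the $L^{10}$ norm of $H_1(\omega)-m+agb(\omega)$ is $O(\err)$. Similarly, the $L^{10}$ norm of $H_2(\omega,\omega')-g$ with respect to $v(\omega,\omega')\,d\PP\,\mu_t(d\omega')$ is $O(S_2+\eps^{0.9}\cN)$. H\"older's inequality now gives
\begin{gather*}
M=am-a^2\lambda g+O(\err),\qquad2Y=a^2\lambda g+O(\err),\qquad dM/dt=-a^2m+2a^3\lambda g+O(\err),\\
dY/dt=-a^2I_0m+a^3g(2I_1+I_2-2I_3)+O(\eps^{0.9}\err).
\end{gather*}
In particular $dY/dt=O(\err)$, which gives the equation for $V$. Substituting $am=V+2a^2\lambda g+O(\err)$ and then $a^2\lambda g=2Y+O(\err)$ gives the equation for $Y$, with
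\[\varpi=\frac{2a}\lambda\big(2(I_1-\lambda I_0)+I_2-2I_3\big).\]
By Lemma~\ref{lem:loop}, $\varpi=(8h_3+o(1))a\lambda\ge c\eps$ after a bounded time.
\end{proof}

\begin{lemma}\label{lem:decay}
If $M=0$ at time $t_1$, then $\cN_{t_1}\le C\eps^{-2}e^{3(T-T')}e^{-\delta(T'-t_1)}$.
\end{lemma}
\begin{proof}
Write $\|f\|=\sup_{t_1\le t\le T'}e^{\delta(T'-t)}|f_t|$ and $\mathcal T=e^{3(T-T')}$. By \eqref{eq:trivial}, $\|\cN\|$ is finite and $\cN\le C\mathcal T$ on $[T'-s,T']$. We solve the equation for $V$ forwards from $V_{t_1}=-2Y_{t_1}$, and the equation for $Y$ backwards from $T'$:
\begin{align*}
|V_t|&\le2e^{-(t-t_1)/2}|Y_{t_1}|+Ce^{-\delta(T'-t)}\|\err\|,\\
|Y_t|&\le Ce^{-2\delta(T'-t)}\mathcal T+C\int_t^{T'}e^{-2\delta(u-t)}\big(\eps|V_u|+\eps^{0.9}\err_u\big)\,du.
\end{align*}
Hence $\|Y\|\le C(\mathcal T+\eps\|Y\|+\eps^{-0.1}\|\err\|)$, and by the first part of Lemma~\ref{lem:ode},
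\begin{equation}\label{eq:mg}
\|m\|+\eps\|g\|\le C(\mathcal T+\eps^{-0.1}\|\err\|).
\end{equation}
Since $e^{\delta s}\le2$, Lemma~\ref{lem:contract} gives
\begin{align*}
\|S_1\|&\le C\big(\mathcal T+\eps^{0.9}(\|m\|+\|S_2\|)+\eps^{1.8}\|\cN\|\big),\\
\|S_2\|&\le C\big(\mathcal T+\|m\|+\|S_1\|+\eps^{0.9}\|\cN\|\big),\\
\|\cN\|&\le C\big(\mathcal T+\|m\|+\|g\|+\|S_1\|+\|S_2\|\big).
\end{align*}
The first two lines and \eqref{eq:mg} yield $\|\err\|\le C(\mathcal T+\eps^{0.8}\|\err\|+\eps^{1.8}\|\cN\|)$, so $\|\err\|\le C(\mathcal T+\eps^{1.8}\|\cN\|)$. The third line then yields $\|\cN\|\le C(\eps^{-1.1}\mathcal T+\eps^{0.7}\|\cN\|)$. For small $\eps$ the last term is absorbed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Give the two systems disjoint labels, and declare that sites from different systems never conflict. For $\theta\in[0,1]$, start a system at $t_1$ with the measure
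\[\zeta\big(\theta W^{(1)}_{t_1}+(1-\theta)W^{(2)}_{t_1}\big).\]
Its law $\PP_{t_1}$ is a mixture with some weights $\vartheta$ and $1-\vartheta$, and $\lambda_{t_1}=\vartheta^2\lambda_{t_1}^{(1)}+(1-\vartheta)^2\lambda_{t_1}^{(2)}\asymp\eps$. The capacity of a chain is at most its capacity in its own system. So Proposition~\ref{prop:flow} applies, uniformly in $\theta$.

Let $F_0$ be the indicator that no mark exceeds $T$, so that $Z(F_0)=a_T$. Choose $\zeta=\zeta(\theta)$ such that $a_T=\frac12$. Then $\zeta(0)=\zeta(1)=1$, and $\zeta\le4$ because $a_{t_1}\in[\frac12,2]$ in all these systems. Both $Z(F)$ and $Z(F_0)$ are power series in $\zeta\theta$ and $\zeta(1-\theta)$. They converge absolutely near each point of the curve, by submultiplicativity.

We have $\zeta\partial_\zeta Z(F)=Z(FN_{t_1})$. Put $\beta=Z(FN_{t_1})/Z(F_0N_{t_1})$. Dropping the conflicts between $T$-clusters shows that $|\beta|\le(1-a_T)^{-2}=4$. By implicit differentiation, the derivative of $Z(F)$ along the curve is
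\[\partial_\theta Z(F-\beta F_0)=\zeta e^{-t_1}\int^\circ H_1\,d\big(W_{t_1}^{(1)}-W_{t_1}^{(2)}\big),\]
where $H_1$ refers to $F-\beta F_0$, the mixed system and time $t_1$. This is at most $C\cN_{t_1}$ in absolute value. For $F-\beta F_0$ we have $M_{t_1}=0$, so Lemma~\ref{lem:decay} applies. It remains to integrate over $\theta$.
\end{proof}

\section{Scaling limit: convergence of $n^{-\nu}X_{\lfloor n\,\cdot\rfloor}$}\label{sec:limit}
We first write the self-avoiding walk as a system. By scaling, $\int_{\R}e^{-u}p_u(x)\,du=c_p|x|^{-d-\alpha}$. We multiply $D$ by $c_p$, which only changes $z$ and $\chi$ by constant factors. If $r_{t_0}$ is a large constant multiple of $R$, then
\[D_0=D-\int_{t_0}^\infty e^{-u}p_u\,du\quad\text{satisfies}\quad0\le D_0(x)\le C_kR^{-d-\alpha}(1+|x|/R)^{-k}\ \text{ for all }k,\qquad\sum_xD_0(x)\asymp R^{-\alpha}.\]
In the \emph{lattice system}, equal sites conflict. The measure $W_{t_0}$ gives a self-avoiding sequence $\sigma$ of $|\sigma|$ vertices of $\Z^d$ the weight $z^{|\sigma|}\prod D_0$. Forgetting the marks, we get $\chi_\infty=\chi(z)$ and $\PP_\infty=\mathbb P_z$.

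A $k$-step walk with steps proportional to $D_0$ is self-avoiding with probability at least $1-Ck^2R^{-d}$. As in Lemma~\ref{lem:step}, for large $R$ the bound $a_{t_0}\le2$ therefore forces $z\sum D_0\le1-c$. Then $|\sigma|$ has a geometric tail, and $1\le r_{t_0}^db_{t_0}(\sigma)\le C|\sigma|$. So the system is regular with a constant independent of $R$, $\lambda_{t_0}\asymp R^{-d}$, and Proposition~\ref{prop:flow} applies for $R\ge R_0$.

We work at $z=z_T$ and write $Z_T$ for $Z$. The map $T\mapsto z_T$ is continuous and $\chi(z_T)\asymp e^T$, so $z\uparrow z_c$ amounts to $T\to\infty$. From now on, constants may depend on $\eps$ and $R$. Dropping the conflicts across the two jumps next to a $t$-cluster gives, for $t\le T$ and $G\ge0$,
\begin{equation}\label{eq:intensity}
\mathbb E_z\Big[\sum_{t\text{-clusters }\sigma}G(\sigma)\Big]\le(1+e^{-t}\chi_\infty)^2\frac{\chi_t}{\chi_\infty}\E_t[G]\le16e^{T-t}\E_t[G].
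\end{equation}
In the same way, the expected number of jumps equal to $x$ with mark in $du$ is at most $\chi_\infty e^{-u}p_u(x)\,du$.

The \emph{skeleton of depth $h$} is the list of the marks larger than $T-h$, shifted by $-T$, and of the endpoints of the $(T-h)$-clusters, divided by $r_T$.

\begin{lemma}\label{lem:skeleton}
As $T\to\infty$, $e^{-T}\chi(z_T)$ converges and the skeleton of each depth converges in distribution. The limits do not depend on $R$ and are rotation invariant. For $h\le T/2$, the measure induced by $Z_T$ on the marks of the skeleton is within $Ce^{4h-\delta T}$ of its limit in total variation.
\end{lemma}
\begin{proof}
Fix a large $t_*$. For $\theta\in[0,1]$, let $\mathcal B_\theta$ be the system started at $t_*-\theta$ whose initial chains are single points of $\R^d$ under Lebesgue measure, two points being in conflict if they are within distance $e^{-\theta/\alpha}$. Proposition~\ref{prop:flow} applies to these systems. Hence there is $t_1$, independent of $T$, such that Proposition~\ref{prop:compare} applies to any two among them and the lattice system, each taken at its own fugacity $z_T$ and restarted at $t_1$.

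A dilation maps $\mathcal B_0$ tuned at $T+\theta$ onto $\mathcal B_\theta$ tuned at $T$ and preserves skeletons. So for a fixed test function $F$ of the skeleton of depth $h$,
\[|Z_{T+\theta}^{\mathcal B_0}(F)-Z_T^{\mathcal B_0}(F)|+|Z_T(F)-Z_T^{\mathcal B_0}(F)|\le Ce^{4h-\delta T}.\]
Thus $Z_T(F)$ converges at this rate, to the same limit as for the rotation invariant system $\mathcal B_0$. Every function of the marks bounded by $1$ is a test function, which gives the claims on total variation and on $Z_T(1)=e^{-T}\chi$. By going to a greater depth, we can allow any frequencies $\xi_i$. The skeletons are tight by \eqref{eq:intensity} and the bound following it, and their laws are symmetric. Their characteristic functions converge, and therefore so do their laws.
\end{proof}

The next lemma recovers the length of a cluster from its skeleton.

\begin{lemma}\label{lem:length}
Let $t_1\le t\le u\le T$ with $T-t$ large. Then $\E_T[N_t]\asymp\ell_T/\ell_t$, and
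\[\Big\|\frac{N_t}{\E_T[N_t]}-\frac{|\omega|}{\ell_T}\Big\|_{L^2(\PP_u)}+\PP_u\big[|\omega|\le\ell_t/2\big]\le Ce^{-c(u-t)}.\]
\end{lemma}
\begin{proof}
Put $c_u=\E_u[N_t]/\ell_u$ and $d_u=\|N_t-c_u|\omega|\|_{L^2(\PP_u)}/\ell_u$, so that $c_t=1/\ell_t$ and $d_t\le K/\ell_t$. The function $N_t-c_u|\omega|$ is additive over $u$-clusters and centred under $\PP_u$. By Lemma~\ref{lem:step}, its norm in $L^2(\PP_{u+s})$ is at most $C\sqrt L\,\ell_ud_u$, while $\ell_{u+s}\asymp L\ell_u$. Hence $|c_{u+s}-c_u|+d_{u+s}\le CL^{-1/2}d_u$. Iterating with a large fixed $s$ and one shorter step, we get $d_u+|c_T-c_u|\le Ce^{-c(u-t)}/\ell_t$ and $c_T\asymp1/\ell_t$. This proves the first claim and the $L^2$ bound.

Let $\pi_u=\PP_u[|\omega|\le\ell_t/2]$. The Paley--Zygmund inequality gives $\pi_t\le1-1/(4K^2)$. All subclusters of a short cluster are short, so
\[\pi_{u+s}\le2\sum_{k\ge1}(1-q)q^{k-1}\pi_u^k\le CL^{-1}\frac{\pi_u}{1-\pi_u}.\]
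We iterate in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
We begin with the exponent. Here $\ell_T$ is always computed at $z_T$. For $h\in[0,2]$ and $y\ge0$, let
\[\Phi_T(h,y)=e^hZ_T\big(e^{-y|\omega|/\ell_T}1_{\{\text{no mark exceeds }T-h\}}\big).\]
This is the value of $a_{T-h}$ at fugacity $z_Te^{-y/\ell_T}$. So $y_T(h)=\ell_T\log(z_T/z_{T-h})$ is the solution of $\Phi_T(h,y)=\frac12$.

By Lemma~\ref{lem:length}, for bounded $y$ we can replace $|\omega|/\ell_T$ by $N_{T-h'}/\E_T[N_{T-h'}]$ at a cost $Ce^{-ch'}$. Also, $N_{T-h'}$ has $L^2(\PP_T)$ norm at most $Ce^{h'}$. Take for $h'$ a small multiple of $T$ and apply the total variation bound of Lemma~\ref{lem:skeleton}. We obtain $|\Phi_{T+\theta}-\Phi_T|\le Ce^{-cT}$ for $\theta\in[0,1]$, and the same bound between two values of $R$.

By Lemma~\ref{lem:length}, $|\omega|/\ell_T$ is tight in $(0,\infty)$ under $\PP_{T-h}$. So $y_T(h)$ is bounded, and $-\partial_y\Phi_T\asymp1$ on bounded sets. Moreover \eqref{eq:a} gives $\Phi_T(1,0)=a_{T-1}\ge\frac23$. Therefore
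\begin{equation}\label{eq:y}
y_T(h)=y(h)+O(e^{-cT})\quad\text{uniformly in }h\in[0,2],
\end{equation}
where $y(\cdot)$ does not depend on $R$ and $y(1)>0$.

Put $\Delta(T)=\log(z_T/z_{T-1})=y_T(1)/\ell_T$. By \eqref{eq:y}, $\Delta(T-1)/\Delta(T)=\varrho+O(e^{-cT})$ with $\varrho=y(2)/y(1)-1$. Since $\Delta(T)\asymp1/\ell_T$, Proposition~\ref{prop:flow}(iii) shows that
\[\frac1\gamma\overset{\text{def}}{=}\log\varrho=1-\frac\eps{4\alpha}+o(\eps).\]
Summing, $\Sigma(T)=\log(z_c/z_T)=\sum_{j\ge1}\Delta(T+j)=\Delta(T)\big((\varrho-1)^{-1}+O(e^{-cT})\big)$. Using \eqref{eq:y} again, $\log(\Sigma(T-h)/\Sigma(T))$ converges exponentially fast, uniformly in $h\in[0,2]$. Its limit is bounded and additive in $h$, so it equals $h/\gamma$. It follows that $e^{T/\gamma}\Sigma(T)$ has a positive limit. Since $e^{-T}\chi(z_T)$ also has one, \eqref{eq:gamma} is proved. We note that $\ell_T\Sigma(T)\to y(1)/(\varrho-1)$.

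We turn to the path. Let $X^h$ be the path that stays at $\sigma^-$ while $X$ runs through a $(T-h)$-cluster $\sigma$. By \eqref{eq:intensity},
\begin{equation}\label{eq:approx}
\mathbb P_z\big[\max\nolimits_i|X_i-X^h_i|>\eta r_T\big]\le Ce^h(\eta e^{h/\alpha})^{-Q},
\end{equation}
which tends to $0$ as $h\to\infty$ for each $\eta>0$. Fix $h$. By \eqref{eq:intensity} and Lemma~\ref{lem:length}, the durations $|\sigma|/\ell_T$ of the $(T-h)$-clusters are tight in $(0,\infty)$. As $h'\to\infty$ they are approximated in probability, uniformly in large $T$, by $N_{T-h'}(\sigma)/\E_T[N_{T-h'}]$. For fixed $h'$, these ratios converge jointly with the skeleton by Lemma~\ref{lem:skeleton}. So the values and durations of the step function $X^h$ converge jointly, and the limiting durations are positive. Hence $(n/\ell_T,X^h_{\lfloor n\,\cdot\rfloor}/r_T)$ converges in distribution for the $J_1$ topology. By \eqref{eq:approx} the same holds for $X$. Consequently
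\[\big(n\log(z_c/z),\ \chi(z)^{-1/\alpha}X_{\lfloor n\,\cdot\rfloor}\big)\]
has a limit in distribution, which is rotation invariant and does not depend on $R$. Its first coordinate $\tau$ is positive, so we may write it as $(\tau,\tau^\nu\mathsf X)$. By \eqref{eq:gamma}, this is \eqref{eq:limit} with $B=(Az_c^{-\gamma})^{-1/\alpha}$.

Finally, let $y>0$ and define $z'$ by $\log(z_c/z')=(1+y)\log(z_c/z)$. For a bounded continuous function $G$ of $Bn^{-\nu}X_{\lfloor n\,\cdot\rfloor}$, we have $\mathbb E_z[(z'/z)^nG]=\mathbb E_{z'}[G]\chi(z')/\chi(z)$. In the limit,
\[\mathbb E[e^{-y\tau}G(\mathsf X)]=(1+y)^{-\gamma}\,\mathbb E[G(\mathsf X)].\]
So $\tau$ is a Gamma variable of shape $\gamma$, independent of $\mathsf X$.
\end{proof}

\begin{rem}\label{rem:stable}
The path $\mathsf X$ has too few small jumps to be $\alpha$-stable. Put $\eta=\eps/(10\alpha)$ and $x=e^{-(1-\eta)h/\alpha}$. By \eqref{eq:intensity}, Lemma~\ref{lem:length} and Proposition~\ref{prop:flow}(iii), the expected number of marks larger than $T-h$ is at most $Ce^{(1-2\eta)h}$. As $p$ and $D_0$ decay faster than any power, the expected number of other steps longer than $xr_T$ is at most $C$ when $T$ is large. So $\tau^\nu\mathsf X$ has on average $O(x^{-\alpha(1-\eta)})$ jumps larger than $x$, whereas an $\alpha$-stable process has order $x^{-\alpha}$ of them.
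\end{rem}

\section{Capacity of the range: hyperscaling of the mean}\label{sec:cap}
We keep $z=z_T$. Let $X'$ be an independent copy of $X$, and let $|X-X'|$ be the number of $x\in\Z^d$ such that $x+X'$ meets $X$. Then
\[\mathsf C_T\overset{\text{def}}{=}\mathbb E_z[n]\,\mathbb E_z[\Capa_z(X)]=\mathbb E|X-X'|.\]
As in \cite{Chang}, we read off a capacity from the probability of being hit by a walk that starts far away. Here that walk is the part of $X$ which follows a very long jump.

\begin{rem}\label{rem:LLN}
The ratio $\Capa_z(X)/\mathbb E_z[\Capa_z(X)]$ does not tend to $1$ in probability. Indeed, $X$ is a single $(T-h)$-cluster with probability at least $e^{-h}/2$. By \eqref{eq:intensity}, the conditional mean of $\mathbb E_z[n]\Capa_z(X)$ on this event is at most $Ce^hr_{T-h}^d$. By Theorem~\ref{thm:cap}, this is at most $Ce^{-h/2}\mathsf C_T$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
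Each walk is a single $T$-cluster with probability at least $\frac12$. Together with \eqref{eq:intensity}, this gives $\lambda_T/4\le\mathsf C_T/r_T^d\le256\lambda_T$. So the bounds on $g_*$ follow from Proposition~\ref{prop:flow}(ii). Since $\chi(z_T)^{1/\alpha}/r_T$ converges, it suffices to show that $\mathsf C_T/r_T^d$ has a limit which does not depend on $R$.

For $t=T+u$ with $u\ge0$, and two independent $t$-clusters $\omega,\omega'$ started at $0$,
\[r_t^dI_0(t)=\E\Big[\sum_{x\in\Z^d}v(\omega,x+\omega')\,p\big((x-\omega^+)/r_t\big)\Big].\]
The law $\PP_t$ is $\mathbb P_z$ conditioned on having no mark larger than $t$, an event of probability at least $\max(\frac12,1-e^{-u})$. In the non-zero terms, $|x-\omega^+|$ is at most the sum of the two diameters, which is tight on the scale $r_T$. Moreover $|X-X'|/r_T^d$ is bounded in $L^2$. Indeed, it is at most $C\sum(\br\sigma_T+\br{\sigma'}_T)^d$, the sum being over pairs of $T$-clusters, and the $T$-clusters of a walk are dominated, up to a constant factor, by a geometric number of independent ones. Therefore
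\[I_0(T+u)=e^{-ud/\alpha}\big(p(0)\,\mathsf C_T/r_T^d+o(1)\big)\quad\text{as }u\to\infty,\text{ uniformly in large }T.\]
On the other hand, $\frac d{dt}\chi_t^{-1}=-e^{-t}(1-I_0(t))$, so
\[\int_h^\infty e^{-u}I_0(T+u)\,du=e^{-h}-\frac{e^T}{\chi_{T+h}}+\frac{e^T}{\chi_\infty}.\]
By Lemma~\ref{lem:skeleton}, for each $h$ the right side converges as $T\to\infty$ to a limit independent of $R$. Divide by $\int_h^\infty e^{-u(1+d/\alpha)}du$, let $T\to\infty$, and then let $h\to\infty$. This shows that $\mathsf C_T/r_T^d$ converges to a limit independent of $R$.

For the last assertion of the theorem, \eqref{eq:gamma} and the convexity of $\chi$ give $\mathbb E_z[n]=z\chi'(z)/\chi(z)\sim\gamma z_c/(z_c-z)$.
\end{proof}

\end{document}
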